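\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newcommand{\Mod}[1]{\ (\mathrm{mod}\ #1)}
\newcommand{\E}{\mathbb{E}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\sumchi}{\sideset{}{^*}\sum_{\chi\Mod{q}}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{conjecture}{Conjecture}
\numberwithin{equation}{section}

\begin{document}
\title[Ingham's exponent up to the critical line]{Zeros of Dirichlet $L$-functions: Ingham's Exponent up to the Critical Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the primitive Dirichlet $L$-functions of modulus $q$ have $O((qT)^{1-\frac43(\sigma-\frac12)}\log qT)$ zeros of real part at least $\sigma$ and height at most $T$, uniformly for $q\ge1$, $T\ge3$ and $\sigma\geq1/2$. The constant $4/3$ replaces Dickinson's $69/64-\epsilon$ and, for the Riemann zeta-function, Conrey's $8/7-\epsilon$. A sharper form of the estimate holds down to heights of order $1/\log q$. The proof rests on a bound of the correct order for a mollified fourth moment, uniform in $q$ and $t$. We also show that the Density Hypothesis, with a single logarithm, holds on average over the moduli $Q<q\le2Q$ when $T\le Q$.
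\end{abstract}

\maketitle

\section{Introduction}

Let $N(\sigma,T,\chi)$ count, with multiplicity, the zeros $\beta+i\gamma$ of $L(s,\chi)$ with $\beta\ge\sigma$ and $|\gamma|\le T$. A star restricts a sum over characters to the $\phi^*(q)$ primitive ones. We allow $q=1$, so that $\zeta(s)$ is included. The following conjecture is a standard substitute for the Generalised Riemann Hypothesis. As in \cite{Dickinson}, we state it with the power of the logarithm that is correct at $\sigma=1/2$.

\begin{conjecture}[Density Hypothesis]\label{DH}
For $q\ge1$, $T\ge3$ and $1/2\le\sigma\le1$,
$$\sumchi N(\sigma,T,\chi)\ll(qT)^{2(1-\sigma)}\log(qT).$$
\end{conjecture}

Near the critical line there are two kinds of approximation to this. The first has the better exponent. Extending Ingham's theorem \cite{Ingham} for $\zeta(s)$, Montgomery \cite[Theorem 12.1]{Topics} proved that
\begin{equation}\label{Mont}
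\sum_{\chi\Mod q}N(\sigma,T,\chi)\ll(qT)^{\frac{3(1-\sigma)}{2-\sigma}}\log^9(qT)\qquad(1/2\le\sigma\le4/5).
\end{equation}
For $\zeta(s)$, Chourasiya and Simoni\v{c} \cite{CS} obtain $(7-5\sigma)/(2-\sigma)$ as the power of the logarithm. Because of the logarithms, such bounds are worse than trivial until $\sigma-1/2$ has order $\log\log(qT)/\log(qT)$.

Estimates of the second kind lose nothing at $\sigma=1/2$, and take the form
\begin{equation}\label{Selbergtype}
\sumchi N(\sigma,T,\chi)\ll(qT)^{1-c(\sigma-\frac12)}\log(qT).
\end{equation}
Conjecture \ref{DH} is the case $c=2$. For $q=1$, Selberg \cite{SelbergZ} obtained $c=1/4$, Jutila \cite{Jutila83} any $c<1$, and Conrey \cite{Conrey} any $c<8/7$ (see \cite{Baluyot} for a proof). Selberg \cite{SelbergL} also treated the $q$-aspect, in ranges of height as short as $1/\log q$. Hiary and Zhao \cite{HZ} give an explicit version for prime $q$, with $c<1/4$. In both aspects together, Dickinson \cite[Theorem 1.1]{Dickinson} proved for $T\ge q^\epsilon$ and $c<69/64$ that
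\begin{equation}\label{Dick}
\sumchi N(\sigma,T,\chi)\ll_\epsilon(qT)^{2-2\sigma}\log^5(qT)+(qT)^{1-c(\sigma-\frac12)}\log^2(qT)\log\log(qT).
\end{equation}

We obtain the exponent of \eqref{Mont} with no loss at the critical line, for every modulus, and for all heights down to the mean spacing of the zeros.

\begin{theorem}\label{density}
Let $q\ge1$, $T\ge1/\log(3q)$ and $1/2\le\sigma\le4/5$, and put $C=q(T+3)$. Then
$$\sumchi N(\sigma,T,\chi)\ll\phi^*(q)\,T\log C\cdot\frac{C^{-\frac{2\sigma-1}{2-\sigma}}}{\big(1+(2\sigma-1)\log C\big)^2},$$
with an absolute implied constant.
\end{theorem}

We have $1-\frac{2\sigma-1}{2-\sigma}=\frac{3(1-\sigma)}{2-\sigma}$. For $4/5\le\sigma\le1$ and $T\geq1$ the sum is $O_\epsilon((qT)^{(2+\epsilon)(1-\sigma)})$ by a theorem of Jutila \cite[Theorem 1]{Jutila77}. This gives the following corollary.

\begin{corollary}\label{cor}
For $q\ge1$, $T\ge3$ and $1/2\le\sigma\le1$,
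$$\sumchi N(\sigma,T,\chi)\ll(qT)^{\frac{3(1-\sigma)}{2-\sigma}}\log(qT).$$
In particular, \eqref{Selbergtype} holds with $c=4/3$.
\end{corollary}

Compared with \eqref{Dick}, the constant rises from $69/64-\epsilon$ to $4/3$, the surplus logarithms disappear, and the condition $T\ge q^\epsilon$ is removed. The case $q=1$ improves on Conrey's constant. At the other extreme, $T=1/\log(3q)$ in Theorem \ref{density} shows that the proportion of primitive $L$-functions of modulus $q$ with a real zero in $[\sigma,1]$ is $O(q^{-\frac43(\sigma-\frac12)})$ for $1/2\le\sigma\le4/5$.

Further from the critical line, stronger results are known. Guth and Maynard \cite{GM} improve Ingham's exponent for $\sigma>7/10$, and \cite{CGL} carries their method over to Dirichlet $L$-functions. The preprint \cite{OpenAI} gives the zero-free half-plane $\Re s>7/8$. None of these affects the region near $\sigma=1/2$.\footnote{A footnote in \cite{CPT} refers to an announced proof of the Riemann Hypothesis. We have not seen that work and do not know its scope. The Riemann Hypothesis for an $L$-function would of course supersede any density estimate for it with $\sigma>1/2$. Nothing below depends on that announcement or on \cite{OpenAI}.}

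The earlier estimates of type \eqref{Selbergtype} come from a mollified second moment, and $c$ is determined by the length of the mollifier. We use a very short mollifier, and higher moments. Fix a smooth function $\omega:\mathbb R\to[0,1]$ with $\omega(x)=1$ for $x\le0$ and $\omega(x)=0$ for $x\ge1$.

\begin{theorem}\label{moment}
Let $\eta>0$ be a sufficiently small constant. For $q\ge1$ and $T\ge1$ with $qT\ge3$, put
$$M(s,\chi)=\sum_{d}\frac{\mu(d)\chi(d)}{d^s}\,\omega\Big(\frac{\log d}{\eta\log(qT)}-1\Big).$$
Then
$$\sumchi\int_T^{2T}\big|L(\tfrac12+it,\chi)M(\tfrac12+it,\chi)\big|^4dt\ll_\eta\phi^*(q)T.$$
\end{theorem}

Asymptotics for twisted or mollified fourth moments are known in the $t$-aspect \cite{HY,BBLR}, and at the central point for prime moduli \cite{Zacharias} and general moduli \cite{GWZ}. We need only an upper bound, but it must be uniform in both aspects and lose no logarithm. As in the work on twisted second moments in \cite{BCR,BPRZ,Dickinson}, the off-diagonal error terms are controlled by an estimate of Bettin and Chandee \cite{BC}. The off-diagonal main terms are not evaluated. We write them as a sum of squares and bound that directly.

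Our method also reaches the conjectured exponent after an average over the modulus.

\begin{theorem}\label{average}
For $3\le T\le Q$,
$$\sum_{Q<q\le2Q}\ \sup_{1/2\le\sigma\le1}\ \frac{1}{(qT)^{2(1-\sigma)}\log(qT)}\sumchi N(\sigma,T,\chi)\ll Q.$$
\end{theorem}

Thus, given $3\le T\le Q$, the inequality of Conjecture \ref{DH} holds with implied constant $K$, for all $\sigma$ at once, for all but $O(Q/K)$ of the moduli $Q<q\le 2Q$. The new part is again the neighbourhood of the critical line, where the classical large sieve estimates \cite[Theorem 12.2]{Topics} lose logarithms.

We do not prove Conjecture \ref{DH} for an individual modulus. Our argument stops at $c=4/3$ because of sums of length slightly above $(qT)^{1/3}$. Their cubes are too long for the large sieve, so only their fourth moments are available to us.

Section \ref{secmoment} contains the proof of Theorem \ref{moment}, in a form that is also valid off the critical line. Theorem \ref{density} is proved in Section \ref{secdensity} and Theorem \ref{average} in Section \ref{secaverage}.

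From now on $\eta\le10^{-3}$ is a small fixed positive constant. Implied constants may depend on $\eta$ and on fixed smooth functions, except that those in exponents $O(\eta)$ are absolute. We write $e(x)=e^{2\pi ix}$, $\tau(n)$ for the divisor function and $c_q(h)$ for the Ramanujan sum. A star on a sum over residues restricts it to reduced residues.

\section{The Mollified Fourth Moment}\label{secmoment}

\subsection{Initial Manipulations}

We use three averages of a function $f(\chi,t)$. In the first two, $q\not\equiv2\Mod4$, since otherwise there are no primitive characters.

\begin{itemize}
\item[(I)] Let $T\ge1$, $C=qT$ and
$$\E f=\frac1{\phi^*(q)}\sumchi\int f(\chi,Ty)\,d\nu(y).$$
Here $\nu$ is a fixed probability measure with a smooth density that is supported in $[1/4,4]$ and positive on $[1/2,3]$.
\item[(II)] The same, with $T=1$ and with $\nu$ the unit mass at a point of $[-4,4]$. All estimates will be uniform in this point.
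\item[(III)] Let $3\le T\le Q$, $C=QT$ and
$$\E f=\frac1{Q^2T}\sum_{Q<q\le2Q}\ \sumchi\int_{-4T}^{4T}f(\chi,t)\,dt.$$
\end{itemize}
In each case $\E1\ll1$ and $q(|t|+2)\ll C$. We assume that $C$ is large and write $\LL=\log C$. Put $\Delta=C/\LL$ in cases (I) and (II), and $\Delta=C^{3/2}$ in case (III).

In cases (I) and (II) we pass to additive characters by Gauss sums, and then extend the sum to all $\chi\Mod q$. Since $\phi^*(q)\gg\phi(q)^2/q$, orthogonality gives
\begin{equation}\label{additive}
\E\Big|\sum_na_n\chi(n)n^{-it}\Big|^2\ll\frac1{\phi(q)}\sideset{}{^*}\sum_{r\Mod q}\int\Big|\sum_na_ne\Big(\frac{rn}q\Big)n^{-iTy}\Big|^2d\nu(y)
\end{equation}
for any finite sequence $a_n$. There is no coprimality condition on $n$ on the right. We write $\hat\nu(x)=\int e^{-ixy}d\nu(y)$.

\begin{lemma}[Large sieve]\label{sieve}
For each of the three averages, and every integer $k\ge1$,
$$\E\Big|\sum_{n\le N}a_n\chi(n)n^{-it}\Big|^{2k}\ll\Big(1+\frac{N^k}{\Delta}\Big)\Big(\sum_{n\le N}|a_n|^2\tau(n)^k\Big)^k.$$
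\end{lemma}

\begin{proof}
By Cauchy's inequality and the submultiplicativity of $\tau$,
\begin{equation}\label{convolution}
\sum_n\Big|\sum_{n_1\cdots n_k=n}a_{n_1}\cdots a_{n_k}\Big|^2\le\Big(\sum_n|a_n|^2\tau(n)^k\Big)^k.
\end{equation}
It is therefore enough to bound the mean square by $O((1+N/\Delta)\sum|a_n|^2)$. In case (III), Gallagher's hybrid large sieve \cite[Theorem 3]{Gallagher} gives the factor $1+N/(Q^2T)$, and $Q^2T\ge C^{3/2}$.

In the other cases we must avoid losing a factor $\phi(q)/\phi^*(q)$. Apply the fundamental lemma of the sieve \cite[Lemma 6.3]{IK} to the primes $p\mid q$ with $p<\LL^{1/20}$. It gives weights $|\lambda_d|\le1$, supported on $d\mid q$ with $d\le\LL^{1/2}$, such that
$$\sum_{d\mid r}\lambda_d\ge\mathbf 1_{(r,q)=1},\qquad\sum_d\frac{\lambda_d}d\ll\prod_{p\mid q,\ p<\LL^{1/20}}\Big(1-\frac1p\Big)\ll\frac{\phi(q)}q.$$
The last step holds because $q$ has $O(\LL)$ prime factors, so the omitted ones have a bounded sum of reciprocals. Insert this majorant in \eqref{additive} and open the square. We obtain
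$$\frac1{\phi(q)}\sum_{m,n\le N}a_m\overline{a_n}\,\mathcal K(m-n)\,\hat\nu\Big(T\log\frac mn\Big),\qquad\mathcal K(h)=\sum_{d:\ (q/d)\mid h}\lambda_d\frac qd.$$
We have $\hat\nu(T\log(m/n))\ll(1+T|m-n|/N)^{-2}$, trivially so in case (II). Also $\mathcal K(0)\ll\phi(q)$, and
$$\sum_{h\ne0}|\mathcal K(h)|\Big(1+\frac{T|h|}N\Big)^{-2}\ll\LL^{1/2}\frac NT\ll\phi(q)\frac N\Delta.$$
The bound follows from $2|a_ma_n|\le|a_m|^2+|a_n|^2$.
\end{proof}

For $K\ge1$, call a smooth function $F:\mathbb R\to\mathbb C$ \emph{$K$-regular} if it is supported in $[-1,1]$ and $F^{(j)}\ll_jK^j$ for all $j\ge0$. Then
\begin{equation}\label{fourier}
F(x)=\int\hat F(\xi)e^{i\xi x}d\xi,\qquad\int|\hat F(\xi)|(1+|\xi|)^jd\xi\ll_jK^{j+1}.
\end{equation}
Write $F[x]=F(\log x/\LL)$. For $K$-regular $F$ and $G$ define
$$M_F=\sum_d\frac{\mu(d)F[d]\chi(d)}{d^{1/2+it}},\qquad S_G=\sum_m\frac{G[m]\chi(m)}{m^{1/2+it}},\qquad a_{F,G}(n)=\sum_{dm=n}\mu(d)F[d]G[m].$$
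The coefficients $a_{F,G}(n)$ of $M_FS_G$ behave like sieve weights. We see this by Fourier expansion, as in \cite[Appendix D]{GT}. For $\Xi\ge1$ put $\varrho_\Xi(p)=\min(2,\Xi\log p/\LL)$. Splitting at $p=C^{1/\Xi}$ and using Mertens' estimates, we have
\begin{equation}\label{mertens}
\sum_{p\le C^2}\frac{\varrho_\Xi(p)}p\le2\log\Xi+O(1).
\end{equation}

\begin{lemma}\label{coefficients}
Let $F,G$ be $K$-regular, let $k\ge0$ be fixed, and let $C^\eta\le x\le C^2$. Then
$$\sum_n\frac{|a_{F,G}(n)|^2\tau(n)^k}n\ll_kK^{O_k(1)},\qquad\sum_{n\le x}|a_{F,G}(n)|^2\tau(n)^k\ll_kK^{O_k(1)}\frac x\LL.$$
\end{lemma}

\begin{proof}
The coefficients vanish for $n>C^2$, and by \eqref{fourier}
$$a_{F,G}(n)=\iint\hat F(\xi_1)\hat G(\xi_2)\,n^{i\xi_2/\LL}\prod_{p\mid n}\big(1-p^{i(\xi_1-\xi_2)/\LL}\big)\,d\xi_1d\xi_2.$$
The factor at $p$ has modulus at most $\varrho_\Xi(p)$, where $\Xi=1+|\xi_1|+|\xi_2|$. The multiplicative function $g(n)=\tau(n)^k\prod_{p\mid n}\varrho_\Xi(p)^2$ is at most $\tau(n)^{k+2}$. By \eqref{mertens},
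$$\sum_{n\le C^2}\frac{g(n)}n\ll_k\exp\Big(\sum_{p\le C^2}\frac{g(p)}p\Big)\ll_k\Xi^{2^{k+2}}.$$
Any non-negative multiplicative $g\le\tau^{k+2}$ satisfies $\sum_{n\le x}g(n)\ll_k\frac x{\log x}\sum_{n\le x}g(n)/n$, by \cite[Theorem 01]{HT}. Both claims now follow from Cauchy's inequality in $\xi_1,\xi_2$ and \eqref{fourier}.
\end{proof}

Lemmas \ref{sieve} and \ref{coefficients} immediately give a fourth moment for short sums.

\begin{lemma}\label{short}
Let $F,G$ be $K$-regular, with $F(x)=0$ for $x\ge2\eta$ and $G(x)=0$ for $x\ge\frac12-3\eta$. For each of the three averages, $\E|M_FS_G|^4\ll K^{O(1)}$.
\end{lemma}

\subsection{Main Proposition}

When $S_G$ has length close to $C^{1/2}$, the square of $M_FS_G$ is too long for Lemma \ref{sieve} in cases (I) and (II). The next proposition covers this range.

\begin{proposition}\label{middle}
Let $F,G$ be $K$-regular with $K\le2\LL$. Suppose that $F(x)=0$ for $x\ge2\eta$, and that $G$ is supported in $[\frac12-4\eta,\frac12+6\eta]$. For the averages \textup{(I)} and \textup{(II)},
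$$\E|M_FS_G|^4\ll K^{O(1)}.$$
\end{proposition}

The proof occupies the rest of this subsection. Put
$$\alpha(a)=\sum_{d_1d_2m=a}\mu(d_1)\mu(d_2)F[d_1]F[d_2]G[m],\qquad b(n)=\sum_{am=n}\alpha(a)G[m].$$
Then $\alpha(a)\ll\tau(a)^2$, and $\alpha$ is supported in $[C^{1/2-4\eta},C^{1/2+10\eta}]$. The sequence $b=a_{F,G}*a_{F,G}$ is supported in $J=[C^{1-8\eta},C^{1+16\eta}]$. By \eqref{additive},
\begin{equation}\label{start}
\E|M_FS_G|^4\ll\frac1{\phi(q)}\sum_{h\in\mathbb Z}c_q(h)D(h),
\end{equation}
where
$$D(h)=\sum_nb(n+h)\overline{b(n)}\,k_h(n),\qquad k_h(x)=\frac{\hat\nu(T\log(1+h/x))}{\sqrt{x(x+h)}}.$$
We shall compare $D(h)$ with
$$D^\sharp(h)=\sum_{\ell\ge1}c_\ell(h)\int B_\ell(x+h)\overline{B_\ell(x)}\,k_h(x)\,dx,\qquad B_\ell(x)=\sum_{\ell\mid a}\frac{\alpha(a)}aG[x/a].$$
Each $B_\ell$ is smooth and supported in $J$, and $B_\ell=0$ for $\ell>C^{1/2+10\eta}$.

\subsubsection{The Diagonal}
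By \eqref{convolution} and Lemma \ref{coefficients}, and since $c_\ell(0)=\phi(\ell)$,
\begin{equation}\label{diagonal}
D(0)=\sum_n\frac{|b(n)|^2}n\ll K^{O(1)},\qquad D^\sharp(0)\ge0.
\end{equation}

\subsubsection{The Off-diagonals}
We quote \cite[Corollary 1]{BC}, which sharpens a theorem of Duke, Friedlander and Iwaniec \cite{DFI}.

\begin{lemma}[Bettin--Chandee]\label{determinant}
Let $h\ne0$ and $P>1$. For $i=1,2$, let $\alpha_i$ be a sequence supported in $[A_i/2,A_i]$, and let $f_i$ be smooth and supported in $[M_i/2,M_i]$, with $f_i^{(j)}\ll_j(P/M_i)^j$ for all $j\geq0$. Put $R=\frac{A_1M_1}{A_2M_2}+\frac{A_2M_2}{A_1M_1}$. Then
\begin{multline*}
\sum_{a_1m_1-a_2m_2=h}\alpha_1(a_1)\alpha_2(a_2)f_1(m_1)f_2(m_2)\\
=\sum_{(a_1,a_2)\mid h}\frac{(a_1,a_2)}{a_1a_2}\alpha_1(a_1)\alpha_2(a_2)\int f_1\Big(\frac{x+h}{a_1}\Big)f_2\Big(\frac x{a_2}\Big)dx\\
+O_\epsilon\Big((PR)^{3/2}\|\alpha_1\|_2\|\alpha_2\|_2(A_1A_2)^{7/20}(A_1+A_2)^{1/4+\epsilon}(M_1M_2)^\epsilon\Big).
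\end{multline*}
\end{lemma}

\begin{lemma}\label{offdiagonal}
We have $\sum_{h\ne0}|c_q(h)|\,|D(h)-D^\sharp(h)|\ll\phi(q)$.
\end{lemma}

\begin{proof}
Let $H=C^{1+17\eta}/T=qC^{17\eta}$. Both $D(h)$ and $D^\sharp(h)$ vanish for $|h|>C^{1+16\eta}$, so in case (II) there are no terms with $|h|>H$. In case (I) such terms are negligible, since $T|\log(1+h/x)|\ge C^\eta$ when $x,x+h\in J$, and $\hat\nu$ decays rapidly.

Let $0<|h|\le H$. Choose a smooth $W$ that equals $1$ on $J$, is supported in $[\frac12C^{1-8\eta},2C^{1+16\eta}]$, and has $x^jW^{(j)}(x)\ll_j1$. We may replace $k_h(x)$ by $k_h(x)W(x)W(x+h)$. On the support of this function, $x$ and $x+h$ are $C^{1+O(\eta)}$. Moreover $T|h|\le C^{1+17\eta}$, and the derivatives of $\hat\nu$ are bounded. Hence the function and its first four derivatives with respect to $\log x$ are $O(C^{-1+O(\eta)})$. By Mellin inversion,
$$k_h(x)W(x)W(x+h)=\int\tilde k(v)x^{iv}dv,\qquad\tilde k(v)\ll C^{-1+O(\eta)}(1+|v|)^{-4}.$$
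It follows that
$$D(h)=\int\tilde k(v)\sum_{a_1m_1-a_2m_2=h}\alpha(a_1)\,\overline{\alpha(a_2)}a_2^{iv}\,G[m_1]\,\overline{G[m_2]}m_2^{iv}\,dv.$$

Split the four variables into dyadic ranges, smoothly for $m_1$ and $m_2$. There are $O(\LL^4)$ pieces, and every variable has size $C^{1/2+O(\eta)}$. As $K\le2\LL$, Lemma \ref{determinant} applies with $P=2+|v|$. Its error term is
$$\ll(1+|v|)^{3/2}C^{\frac12+\frac7{20}+\frac18+O(\eta)}=(1+|v|)^{3/2}C^{\frac{39}{40}+O(\eta)}.$$
After summing over the pieces and integrating over $v$, the main terms give
$$\sum_{(a_1,a_2)\mid h}\frac{(a_1,a_2)}{a_1a_2}\alpha(a_1)\overline{\alpha(a_2)}\int G\Big[\frac{x+h}{a_1}\Big]\overline{G\Big[\frac x{a_2}\Big]}k_h(x)\,dx.$$
This equals $D^\sharp(h)$, because $\sum_{\ell\mid d}c_\ell(h)=d\,\mathbf 1_{d\mid h}$. Thus $D(h)-D^\sharp(h)\ll C^{-1/40+O(\eta)}$. Finally,
$$\sum_{0<|h|\le H}|c_q(h)|\le\sum_{0<|h|\le H}(h,q)\le2\tau(q)H\ll\phi(q)C^{18\eta},$$
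and the lemma follows for small $\eta$.
\end{proof}

\subsubsection{The Off-diagonal Main Terms}
The saving from the mollifier enters through the following lemma.

\begin{lemma}\label{euler}
Let $\xi\in\mathbb R$, $u=(1+i\xi)/\LL$ and $y_\ell(u)=\sum_{\ell\mid a}\alpha(a)a^{-1-u}$. Then
$$\sum_{\ell\le C}\ell\,|y_\ell(u)|^2\ll\frac{K^{O(1)}(1+|\xi|)^{12}}{\LL}.$$
\end{lemma}

\begin{proof}
By \eqref{fourier},
$$\alpha(a)a^{-u}=\iiint\hat F(\xi_1)\hat F(\xi_2)\hat G(\xi_3)\,g(a)\,d\xi_1d\xi_2d\xi_3,\qquad\sum_a\frac{g(a)}{a^s}=\frac{\zeta(s+u_3)}{\zeta(s+u_1)\zeta(s+u_2)},$$
where $u_j=u-i\xi_j/\LL$. Since $\Re u_j=1/\LL$, the series converges absolutely at $s=1$. Call its value $E$, and let $\Xi=1+|\xi|+|\xi_1|+|\xi_2|+|\xi_3|$. The bound $1/\zeta(1+z)\ll|z|$ for $\Re z\ge0$ gives $E\ll\Xi^2/\LL$.

The function $g$ is multiplicative, with $|g(p^j)|\le4$ and
$$|g(p)|=|p^{-u_3}-p^{-u_1}-p^{-u_2}|\le1+\varrho_\Xi(p).$$
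The Euler factors $E_p$ of $E$ satisfy $E_p^{-1}=1+O(1/p)$. Therefore
$$\Big|\sum_{\ell\mid a}\frac{g(a)}a\Big|=|E|\prod_{p^r\|\ell}\Big|E_p^{-1}\sum_{j\ge r}\frac{g(p^j)}{p^j}\Big|=|E|\frac{\kappa(\ell)}\ell,$$
where $\kappa\geq0$ is multiplicative, $\kappa(p)\le1+\varrho_\Xi(p)+O(1/p)$ and $\kappa(p^r)\ll1$. Since $\kappa(p)^2\le1+4\varrho_\Xi(p)+O(1/p)$, the bound \eqref{mertens} gives $\sum_{\ell\le C}\kappa(\ell)^2/\ell\ll\LL\,\Xi^8$. Hence
$$\sum_{\ell\le C}\ell\,\Big|\sum_{\ell\mid a}\frac{g(a)}a\Big|^2\ll\frac{\Xi^{12}}\LL.$$
Minkowski's inequality and \eqref{fourier} complete the proof.
\end{proof}

\begin{lemma}\label{dual}
We have $\sum_{h\in\mathbb Z}c_q(h)D^\sharp(h)\ll\phi(q)K^{O(1)}$.
\end{lemma}

\begin{proof}
Put
$$I_\ell(\vartheta,t)=\int_0^\infty B_\ell(x)x^{-1/2-it}e(\vartheta x)\,dx.$$
Open both Ramanujan sums and $\hat\nu$, and apply Poisson summation in $h$. Since the term $h=0$ is included, the result is a sum of squares:
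\begin{equation}\label{squares}
\sum_hc_q(h)D^\sharp(h)=\int\sum_\ell\ \sideset{}{^*}\sum_{r\Mod q}\ \sideset{}{^*}\sum_{j\Mod\ell}\ \sum_{\vartheta\in\frac rq+\frac j\ell+\mathbb Z}|I_\ell(\vartheta,Ty)|^2\,d\nu(y).
\end{equation}

The value $\vartheta=0$ occurs only when $\ell=q$. If $B_q\ne0$ then $q\le C^{1/2+10\eta}$, so $T\ge C^{1/3}$. We are then in case (I), where $t=Ty\ge T/4$. As $x^mB_\ell^{(m)}(x)\ll_m\LL^3$ for every $m\geq0$, repeated integration by parts shows that these terms are negligible.

Now let $\vartheta\ne0$. The function $G_1(x)=G(x)e^{-x}$ is $K$-regular, and with $u=(1+i\xi)/\LL$ we have
$$B_\ell(x)=\int\hat G_1(\xi)\,y_\ell(u)\,x^u\,d\xi.$$
Let $z=\frac12+u-it$, so that $\Re z=\frac12+\frac1\LL$ and $|\Im z|\le4C+|\xi|$. By Stirling's formula, uniformly for $\epsilon>0$,
$$\int_0^\infty x^{z-1}e(\vartheta x)e^{-\epsilon x}dx=\Gamma(z)(\epsilon-2\pi i\vartheta)^{-z}\ll(1+|\xi|)\,|\vartheta|^{-1/2-1/\LL}.$$
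Letting $\epsilon\to0$ gives
$$|I_\ell(\vartheta,t)|\ll Y_\ell\,|\vartheta|^{-1/2-1/\LL},\qquad Y_\ell=\int|\hat G_1(\xi)|(1+|\xi|)|y_\ell(u)|\,d\xi.$$

To sum over $\vartheta$, write $\ell/q=\ell_1/q_1$ in lowest terms. Then $n=q_1\ell\vartheta$ is a non-zero integer with $n\equiv r\ell_1\Mod{q_1}$, and in particular $(n,q_1)=1$. Given $n$, there are at most $\phi(q)/\phi(q_1)$ choices for $r$, and these determine $j$. Therefore
$$\sum_{r,j}\sum_{\vartheta\ne0}|\vartheta|^{-1-2/\LL}\ll\frac{\phi(q)}{\phi(q_1)}\,q_1\ell\ \zeta\Big(1+\frac2\LL\Big)\prod_{p\mid q_1}\big(1-p^{-1-2/\LL}\big)\ll\phi(q)\,\ell\,\LL.$$
In the last step we used $1-p^{-1-2/\LL}\le(1-1/p)(1+2\log p/\LL)$ and $q_1\le C$. So \eqref{squares} is $\ll\phi(q)\big(1+\LL\sum_{\ell\le C}\ell\,Y_\ell^2\big)$. By Minkowski's inequality, Lemma \ref{euler} and \eqref{fourier}, this is $\ll\phi(q)K^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{middle}]
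By Lemma \ref{offdiagonal}, the right side of \eqref{start} equals
$$D(0)-D^\sharp(0)+\frac1{\phi(q)}\sum_{h\in\mathbb Z}c_q(h)D^\sharp(h)+O(1).$$
By \eqref{diagonal} and Lemma \ref{dual}, this is at most $O(K^{O(1)})$.
\end{proof}

\subsection{Proof of Theorem \ref{moment}}

Put $\Omega_\theta(x)=\omega((x-\theta)/\eta)$. Thus $\Omega_\theta[n]$ is $1$ for $n\le C^\theta$ and $0$ for $n\ge C^{\theta+\eta}$. With $\theta_-=\frac12-4\eta$ and $\theta_+=\frac12+5\eta$, define
$$M(s,\chi)=\sum_d\frac{\mu(d)\Omega_\eta[d]\chi(d)}{d^s},\qquad S_\pm(s,\chi)=\sum_m\frac{\Omega_{\theta_\pm}[m]\chi(m)}{m^s}.$$
In case (I) this is the mollifier of Theorem \ref{moment}.

Shifts in $s$ can be absorbed into the weights. Let $\theta\in\{\eta,\theta_-,\theta_+\}$, $\Re u\ge-1/\LL$ and $K\ge1+\LL|u|$. Then
\begin{equation}\label{shift}
F(x)=\Omega_\theta(x)\,e^{-u\LL x}\,\omega(-Kx)
\end{equation}
is $K$-regular, and $F[n]=\Omega_\theta[n]n^{-u}$ for $n\ge1$.

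\begin{proposition}\label{tail}
Let $s=\frac12+\delta+it$ with $-1/\LL\le\delta\le3/2$. For each of the three averages,
\begin{equation}\label{tailplus}
\E\big|(L-S_+)(s,\chi)M(s,\chi)\big|^4\ll C^{-(2+20\eta)\delta}.
\end{equation}
For the averages \textup{(I)} and \textup{(II)},
\begin{equation}\label{tailminus}
\E\big|(L-S_-)(s,\chi)M(s,\chi)\big|^4\ll C^{-19\delta/10}.
\end{equation}
\end{proposition}

\begin{proof}
We use the functional equation in the manner of Ramachandra \cite{Ramachandra}. Write it as $L(z,\chi)=X(z)L(1-z,\bar\chi)$. The factor $X(z)$ is holomorphic for $\Re z<1$, and
$$X(z)\ll_B\big(q(|\Im z|+2)\big)^{1/2-\Re z}\qquad(-B\le\Re z\le1/2).$$
The Mellin transform of $\Omega_{\theta_+}[x]$ is
$$w(u)=-\frac{C^{\theta_+u}}u\int_0^1\omega'(y)C^{\eta uy}dy\ll_j\frac{C^{\theta_+\Re u+\eta\max(0,\Re u)}}{|u|(1+\LL|u|)^j}.$$
Its only pole is at $u=0$, with residue $1$. Start from $S_+(s,\chi)=\frac1{2\pi i}\int_{(2)}L(s+u,\chi)w(u)\,du$ and move the contour to the left. This gives
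$$(L-S_+)(s,\chi)=-\frac1{2\pi i}\int_{\Re(s+u)=-1}X(s+u)L(1-s-u,\bar\chi)w(u)\,du+O(C^{-20}).$$
The error term is the residue $w(1-s)$. It arises only for $q=1$, and then $t\ge C/4$.

In the integrand write $L=(L-S_-)+S_-$. For the first part move to $\Re(s+u)=-B$, where $(L-S_-)(1-s-u,\bar\chi)\ll C^{-\theta_-B}$. This part is
$$\ll_BC^{1/2+B-\theta_-B-\theta_+B}=C^{1/2-\eta B},$$
which is $O(C^{-20})$ for $B=30/\eta$. For the second part move to $u=-\delta-2/\LL+iv$, $v\in\mathbb R$, crossing no pole. On this line $\LL|u|\asymp K_v:=3+\LL|\delta|+\LL|v|$, and $X(s+u)\ll K_v$. Conjugating $S_-$, we obtain for every $j$
$$|(L-S_+)(s,\chi)|\ll_jC^{-\theta_+\delta}\int\big|S_-\big(\tfrac12+\tfrac2\LL+it+iv,\chi\big)\big|\,\frac{\LL\,dv}{K_v^j}+C^{-20}.$$
By \eqref{shift} and Lemma \ref{short},
$$\E\big|S_-\big(\tfrac12+\tfrac2\LL+it+iv,\chi\big)M(s,\chi)\big|^4\ll K_v^{O(1)}.$$
Take $j$ large. Minkowski's inequality and the trivial bound $|M(s,\chi)|\le C$ now give \eqref{tailplus}.

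Next let $K=1+\LL|\delta|\le2\LL$. The function
$$G(x)=\big(\Omega_{\theta_+}(x)-\Omega_{\theta_-}(x)\big)e^{-\delta\LL(x-\theta_-)}$$
is $K$-regular and supported in $[\frac12-4\eta,\frac12+6\eta]$, and $(S_+-S_-)(s,\chi)=C^{-\theta_-\delta}S_G$. By \eqref{shift} and Proposition \ref{middle},
$$\E\big|(S_+-S_-)(s,\chi)M(s,\chi)\big|^4\ll C^{-(2-16\eta)\delta}(1+\LL|\delta|)^{O(1)}\ll C^{-19\delta/10}.$$
Together with \eqref{tailplus}, this proves \eqref{tailminus}.
\end{proof}

Theorem \ref{moment} is trivial when $qT$ is bounded. Otherwise use the average (I). On the critical line we have $\E|S_-M|^4\ll1$ by Lemma \ref{short}, and $\E|(L-S_-)M|^4\ll1$ by \eqref{tailminus}. The theorem follows.\qed

\section{Proof of Theorem \ref{density}}\label{secdensity}

In this section the average is of type (I) or (II). Let $\sigma_0=\frac12+\delta$ with $-1/\LL\le\delta\le3/10$, and put
$$Z=C^{1/(2-\sigma_0)},\qquad A=1+\LL|\delta|,\qquad\BB=Z^{-2\delta}A^{-2}.$$
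Let $k_0=\lceil4/\eta\rceil$, and define
$$f(s,\chi)=L(s,\chi)M(s,\chi)-1,\qquad\Psi(s,\chi)=\log\big(1+|f(s,\chi)|^{2k_0}\big).$$
Ingham \cite{Ingham} detects zeros with the function $1-f^2$. We use $1-f^{2k_0}$, which also vanishes at each zero of $L(s,\chi)$ to at least the same order. The higher power lets us take a different moment of each part of $f$, as one does when raising zero-detecting polynomials to powers (see \cite[Chapter 10]{IK}).

\begin{proposition}\label{logmean}
For all $x\ge\sigma_0$ we have $\E\,\Psi(x+it,\chi)\ll\BB\,C^{-\eta(x-\sigma_0)}$.
\end{proposition}

\begin{proof}
Let $s=x+it$. If $x\ge2$ then
$$|f(s,\chi)|\le\sum_{n>C^\eta}\tau(n)n^{-x}\ll C^{-\eta(x-3/2)}\le C^{-\eta x/4},$$
and so
\begin{equation}\label{far}
|f(s,\chi)|^{2k_0}\ll C^{-2x}.
\end{equation}
This suffices, since $\BB\gg C^{-2}$. From now on let $x\le2$.

Write $S_-(s,\chi)M(s,\chi)=\sum_na(n)\chi(n)n^{-s}$. Then $a(1)=1$, and $a(n)=0$ for $1<n\le C^\eta$ and for $n>C^{1/2-\eta}$. By \eqref{shift} with $u=0$ and Lemma \ref{coefficients},
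\begin{equation}\label{count}
\sum_{1<n\le y}|a(n)|^2\tau(n)^k\ll\frac y\LL\qquad(y\ge1,\ k\le k_0).
\end{equation}
Partial summation gives, for $1\le Y\le C$,
\begin{equation}\label{weighted}
\sum_{n>Y}\frac{|a(n)|^2\tau(n)^k}{n^{1+2\delta}}\ll\frac1\LL\Big(C^{-2\delta}+\int_Y^C\frac{dy}{y^{1+2\delta}}\Big)\ll\frac{Y^{-2\delta}}A.
\end{equation}

Let $I_2=(Z^{1/2},\infty)$, and $I_k=(Z^{1/k},Z^{1/(k-1)}]$ for $3\le k\le k_0$. Since $1<Z^{1/k_0}<C^\eta$,
$$f=(L-S_-)M+\sum_{k=2}^{k_0}f_k,\qquad f_k=\sum_{n\in I_k}\frac{a(n)\chi(n)}{n^s}.$$
For $y\ge0$ and $1\le k\le k_0$ we have $\log(1+(k_0y)^{2k_0})\ll y^{2k}$. Applying this to the largest of the $k_0$ parts of $f$, we find that
\begin{equation}\label{parts}
\Psi\ll|(L-S_-)M|^4+\sum_{k=2}^{k_0}|f_k|^{2k}.
\end{equation}

By \eqref{tailminus}, the first term has average $\ll C^{-19\delta/10}C^{-\eta(x-\sigma_0)}$. This is acceptable, because $Z^2\le C^{5/3}$ and hence $C^{-19\delta/10}\ll\BB$.

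For the other terms we use Lemma \ref{sieve}, in which the bound depends only on the moduli of the coefficients. Every $n$ that occurs has $n^{-x}\le C^{-\eta(x-\sigma_0)}n^{-\sigma_0}$. So it suffices to show that this lemma gives the bound $O(\BB)$ at $x=\sigma_0$.

By \eqref{weighted}, the part of $f_k$ with $n\le\Delta^{1/k}$ has $2k$-th moment
\begin{equation}\label{lowpart}
\ll\big(Z^{-2\delta/k}A^{-1}\big)^k\le\BB.
\end{equation}
For $k=2$ this is the whole of $f_k$. For $k\ge3$, split the rest into blocks $N<n\le2N$, where $N=2^j\Delta^{1/k}<Z^{1/(k-1)}$ and $j\geq 0$. By \eqref{count}, such a block has $2k$-th moment
$$\ll\frac{N^k}\Delta\Big(\frac{N^{-2\delta}}\LL\Big)^k\le\frac{N^{k(1-2\delta)}}{C\LL^2}.$$
These bounds increase geometrically with $j$, and $k/(k-1)\le3/2$. By Minkowski's inequality, the sum of the blocks has $2k$-th moment
$$\ll\frac{Z^{3/2-3\delta}}{C\LL^2}=\frac{Z^{-2\delta}}{\LL^2}\ll\BB.$$
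Here we used $C=Z^{3/2-\delta}$, which is the reason for the choice of $Z$.
\end{proof}

To count zeros we use Selberg's form of Littlewood's lemma \cite[Lemma 14]{SelbergL}, which is also quoted in \cite{HZ}.

\begin{lemma}[Selberg]\label{selberg}
Let $g$ be holomorphic in a neighbourhood of the half-strip $\Re s\ge\sigma_0$, $|\Im s-t_1|\le U$. Suppose that $g(s)=1+o(e^{-\pi\Re s/(2U)})$ uniformly as $\Re s\to\infty$. Then, summing over the zeros $\beta+i\gamma$ of $g$ in the half-strip,
\begin{multline*}
4U\sum\cos\frac{\pi(\gamma-t_1)}{2U}\sinh\frac{\pi(\beta-\sigma_0)}{2U}=\int_{-U}^U\cos\frac{\pi y}{2U}\log|g(\sigma_0+it_1+iy)|\,dy\\
+\sum_\pm\int_{\sigma_0}^\infty\sinh\frac{\pi(x-\sigma_0)}{2U}\log|g(x+it_1\pm iU)|\,dx.
\end{multline*}
\end{lemma}

Given $\sigma$, take $\sigma_0=\sigma-1/\LL$, $U=\pi/(\eta\LL)$ and $g=1-f^{2k_0}$. If $q=1$ we assume that $t_1\ge1$, to avoid the pole. The growth condition holds by \eqref{far}, and $\log|g|\le\Psi$. Let $n(t_1,\chi)$ be the number of zeros of $L(s,\chi)$ with $\beta\ge\sigma$ and $|\gamma-t_1|\le1/\LL$. Each of them contributes $\gg1/\LL$ to the left side in Lemma \ref{selberg}, and all other terms there are non-negative. Hence
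\begin{equation}\label{local}
n(t_1,\chi)\ll\LL\int_{-U}^U\Psi(\sigma_0+it_1+iy,\chi)\,dy+\LL\sum_\pm\int_{\sigma_0}^\infty C^{\eta(x-\sigma_0)/2}\,\Psi(x+it_1\pm iU,\chi)\,dx.
\end{equation}
For $1/2\le\sigma\le4/5$, our choice of $\sigma_0$ gives
$$\BB\asymp C^{-\frac{2\sigma-1}{2-\sigma}}\big(1+(2\sigma-1)\LL\big)^{-2}.$$

Let $\mathcal N(T)$ denote the right side in Theorem \ref{density}. We treat low and high zeros separately.

First let $|t_1|\le1$. Sum \eqref{local} over $\chi$, and apply Proposition \ref{logmean} with the averages (II), for which $C=q$. This gives
$$\sumchi n(t_1,\chi)\ll\phi^*(q)\BB.$$
If $1/\log(3q)\le T\le1$, then $[-T,T]$ is covered by $O(T\LL)$ intervals of length $2/\LL$. So the theorem holds for $T\le1$. (We assumed that $q$ is large, but for bounded $q$ this case is trivial.)

Next let $T_1\ge1$, and use the average (I) with $T_1$ in place of $T$, so that $C=qT_1$. Integrate \eqref{local} over $T_1\le t_1\le2T_1$. Every zero with $\beta\ge\sigma$ and $T_1\le\gamma\le2T_1$ is counted on a set of $t_1$ of measure at least $1/\LL$. All the ordinates on the right of \eqref{local} lie in $[T_1/2,3T_1]$. By Proposition \ref{logmean}, the number of these zeros, summed over $\chi$, is
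$$\ll\phi^*(q)T_1\LL\BB\ll\mathcal N(T_1).$$
The bound $O(\mathcal N(T_1))$ is again trivial when $qT_1$ is bounded. Replacing $\chi$ by $\bar\chi$ gives the same estimate for $-2T_1\le\gamma\le-T_1$.

Finally let $T\geq T_1\ge1$. Since $\frac{2\sigma-1}{2-\sigma}\le\frac12$,
$$\frac{\mathcal N(T_1)}{\mathcal N(T)}\ll\Big(\frac{T_1}T\Big)^{1/2}\frac{\log(q(T+3))}{\log(q(T_1+3))}\ll\Big(\frac{T_1}T\Big)^{1/2}\Big(1+\log\frac T{T_1}\Big).$$
Summing over the powers of two $T_1\le T$, and adding the zeros with $|\gamma|\le1$, we obtain Theorem \ref{density}.\qed

\section{Proof of Theorem \ref{average}}\label{secaverage}

We may assume that $Q$ is large. Use the average (III), so that $C=QT$ and $\Delta=C^{3/2}$. Let $\sigma_0=\frac12+\delta$ with $-1/\LL\le\delta\le1/2$. Define $A$, $f$ and $\Psi$ as in Section \ref{secdensity}, but now take
$$Z=C,\qquad\BB=C^{-2\delta}A^{-2}.$$

\begin{proposition}\label{logmean2}
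With this notation, $\E\,\Psi(x+it,\chi)\ll\BB\,C^{-\eta(x-\sigma_0)}$ for all $x\ge\sigma_0$.
\end{proposition}

\begin{proof}
For $x\ge2$ this follows from \eqref{far}. For $x\le2$ we argue as in Proposition \ref{logmean}, with $S_+$ in place of $S_-$. The coefficients $a(n)$ are now supported on $n\le C^{1/2+8\eta}$, and \eqref{count}, \eqref{weighted} and \eqref{parts} hold as before. By \eqref{tailplus},
$$\E|(L-S_+)M|^4\ll C^{-(2+20\eta)(x-1/2)}\ll\BB\,C^{-\eta(x-\sigma_0)}.$$
The polynomial $f_2^2$ has length at most $C^{1+16\eta}$, and for $k\ge3$ the polynomial $f_k^k$ has length at most $C^{k/(k-1)}$. Neither exceeds $\Delta$. So \eqref{lowpart} applies to the whole of each $f_k$, and no dyadic blocks are needed.
\end{proof}

Let $1/2\le\sigma\le1$ and $\sigma_0=\sigma-1/\LL$. Integrate \eqref{local} over $|t_1|\le T$, and sum over $\chi$ and $q$. Proposition \ref{logmean2} gives
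\begin{equation}\label{averagebound}
\sum_{Q<q\le2Q}\ \sumchi N(\sigma,T,\chi)\ll Q^2T\LL\BB\ll\frac{Q\,C^{2(1-\sigma)}\LL}{(1+(2\sigma-1)\LL)^2}.
\end{equation}
Put $x_j=\frac12+j/\LL$. For $x_j\le\sigma<x_{j+1}$ and $Q<q\le2Q$ we have $N(\sigma,T,\chi)\le N(x_j,T,\chi)$ and $(qT)^{2(1-\sigma)}\log(qT)\asymp C^{2(1-x_j)}\LL$. We bound the supremum over $\sigma$ by a sum over $0\le j\le\LL/2$. By \eqref{averagebound}, the left side in Theorem \ref{average} is
$$\ll Q\sum_{j\ge0}\frac1{(1+2j)^2}\ll Q.$$
This completes the proof.\qed

\begin{thebibliography}{99}

\bibitem{Baluyot} S. A. C. Baluyot, \emph{On the zeros of Riemann's zeta-function}, PhD thesis, University of Rochester, 2017.

\bibitem{BBLR} S. Bettin, H. M. Bui, X. Li and M. Radziwi\l\l, A quadratic divisor problem and moments of the Riemann zeta-function, \emph{J. Eur. Math. Soc.} 22 (2020), 3953--3980.

\bibitem{BC} S. Bettin and V. Chandee, Trilinear forms with Kloosterman fractions, \emph{Adv. Math.} 328 (2018), 1234--1262.

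\bibitem{BCR} S. Bettin, V. Chandee and M. Radziwi\l\l, The mean square of the product of the Riemann zeta-function with Dirichlet polynomials, \emph{J. Reine Angew. Math.} 729 (2017), 51--79.

\bibitem{BPRZ} H. M. Bui, K. Pratt, N. Robles and A. Zaharescu, Breaking the $\frac12$-barrier for the twisted second moment of Dirichlet $L$-functions, \emph{Adv. Math.} 370 (2020), 107175.

\bibitem{CGL} B. Chen, V. Gupta and Y. C. Li, Large value estimates for Dirichlet polynomials, and the density of zeros of Dirichlet's $L$-functions, arXiv:2507.08296.

\bibitem{CPT} S. Chourasiya, N. Paloj\"arvi and T. Trudgian, Arithmetic sums and a zero-density estimate, arXiv:2612.29865.

\bibitem{CS} S. Chourasiya and A. Simoni\v{c}, An explicit form of Ingham's zero density estimate, arXiv:2507.15184.

\bibitem{Conrey} J. B. Conrey, At least two fifths of the zeros of the Riemann zeta function are on the critical line, \emph{Bull. Amer. Math. Soc.} 20 (1989), 79--81.

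\bibitem{Dickinson} G. Dickinson, Zeros of Dirichlet $L$-functions near the critical line, arXiv:2211.06264.

\bibitem{DFI} W. Duke, J. Friedlander and H. Iwaniec, Representations by the determinant and mean values of $L$-functions, in \emph{Sieve Methods, Exponential Sums, and their Applications in Number Theory}, Cambridge Univ. Press, 1997, 109--115.

\bibitem{Gallagher} P. X. Gallagher, A large sieve density estimate near $\sigma=1$, \emph{Invent. Math.} 11 (1970), 329--339.

\bibitem{GWZ} P. Gao, X. Wu and L. Zhao, The mollified fourth moment of Dirichlet $L$-functions, arXiv:2509.24690.

\bibitem{GT} B. Green and T. Tao, Linear equations in primes, \emph{Ann. of Math.} 171 (2010), 1753--1850.

\bibitem{GM} L. Guth and J. Maynard, New large value estimates for Dirichlet polynomials, arXiv:2405.20552.

\bibitem{HT} R. R. Hall and G. Tenenbaum, \emph{Divisors}, Cambridge Univ. Press, 1988.

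\bibitem{HZ} G. Hiary and T. Zhao, Unconditional estimates on the argument of Dirichlet $L$-functions with applications to low-lying zeros, arXiv:2512.14907.

\bibitem{HY} C. P. Hughes and M. P. Young, The twisted fourth moment of the Riemann zeta function, \emph{J. Reine Angew. Math.} 641 (2010), 203--236.

\bibitem{Ingham} A. E. Ingham, On the estimation of $N(\sigma,T)$, \emph{Quart. J. Math.} 11 (1940), 291--292.

\bibitem{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, Amer. Math. Soc., 2004.

\bibitem{Jutila77} M. Jutila, On Linnik's constant, \emph{Math. Scand.} 41 (1977), 45--62.

\bibitem{Jutila83} M. Jutila, Zeros of the zeta-function near the critical line, in \emph{Studies in Pure Mathematics}, Birkh\"auser, 1983, 385--394.

\bibitem{Topics} H. L. Montgomery, \emph{Topics in Multiplicative Number Theory}, Lecture Notes in Math. 227, Springer, 1971.

\bibitem{OpenAI} OpenAI, The quasi-Riemann hypothesis: a zero-free half-plane $\Re s>7/8$, preprint, 2026, \texttt{github.com/openai/math}.

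\bibitem{Ramachandra} K. Ramachandra, A simple proof of the mean fourth power estimate for $\zeta(\frac12+it)$ and $L(\frac12+it,\chi)$, \emph{Ann. Scuola Norm. Sup. Pisa} (4) 1 (1974), 81--97.

\bibitem{SelbergL} A. Selberg, Contributions to the theory of Dirichlet's $L$-functions, \emph{Skr. Norske Vid. Akad. Oslo I} (1946), no. 3.

\bibitem{SelbergZ} A. Selberg, Contributions to the theory of the Riemann zeta-function, \emph{Arch. Math. Naturvid.} 48 (1946), 89--155.

\bibitem{Zacharias} R. Zacharias, Mollification of the fourth moment of Dirichlet $L$-functions, arXiv:1611.09582.

\end{thebibliography}

\end{document}
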